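\documentclass{amsart}
\usepackage{amssymb}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\DeclareMathOperator{\area}{area}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\begin{document}
\title{Refined invariants and upper bounds for real curve counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from above the number of real curves of given genus through real points on a toric surface, for every generic position of the points. When the genus and the lattice perimeter of the polygon are fixed, the largest possible number is comparable to the extreme coefficient of the Block--G\"ottsche invariant, and is at most a constant times the cube root of the number of complex curves. An effective bound in genus zero gives smooth polarized toric surfaces on which at most $N^{0.99}$ of the $N$ rational curves can be real.
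\end{abstract}

\maketitle

\section{Introduction}

Fulton asked how many solutions of an enumerative problem can be real \cite[\S7.2]{Ful84}. Often all of them can. This is so for conics tangent to five conics \cite{RTV97}, for Schubert problems on Grassmannians \cite{Vak06}, and for conics meeting linear spaces \cite{BP13}. For curves through points on a surface, Welschinger's invariants and tropical geometry give strong lower bounds, but much less is known from above. The difficulty is that a construction can choose its points, while an upper bound must handle all of them. We prove such upper bounds on toric surfaces, and find that only a very small part of the curves can be real when the polygon is large compared to its perimeter.

Our starting point is the work of Nicaise, Payne and Schroeter \cite{NPS18}. They cut a linear series over the field of Puiseux series into semialgebraic sets indexed by tropical curves, and conjecture that refined tropical multiplicities are computed by $\chi_{-y}$-genera attached to these sets. That decomposition describes points in a tropical limit. We use an archimedean substitute that makes sense for any points. Real curves are sorted by the winding numbers of the two coordinate functions. The resulting sets are definable in an o-minimal structure, so each contains a bounded number of solutions.

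\subsection{Real and complex Severi degrees}

Let $\Delta\subset\RR^2$ be a lattice polygon with $m$ boundary lattice points and $p$ interior lattice points. Fix $0\le g\le p$ and put $n=m-1+g$. The Severi degree $N_g(\Delta)$ is the number of irreducible curves of geometric genus $g$ with Newton polygon $\Delta$ through $n$ general points of $(\CC^*)^2$. If the points are real, the number of real curves among these depends on the points. Let $R_g(\Delta)$ be its \emph{maximum} over all generic real configurations. The problem is \emph{fully real} if $R_g(\Delta)=N_g(\Delta)$.

The count of rational plane cubics is fully real, and Sottile raised the question for higher degrees \cite[Remark~3.7]{Sot03}. Using the invariants of \cite{Wel05}, Itenberg, Kharlamov and Shustin proved that $\log R_0\sim\log N_0$ for plane curves of growing degree \cite{IKS04}.

The closest earlier result in the other direction is due to Itenberg and Mikhalkin \cite[\S2.4]{IM13}. They show that some curve is non-real when $\Delta$ is a large multiple of a given polygon and the points are close to a generic tropical limit. This does not bound $R_g(\Delta)$, because other configurations might do better.

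\subsection{The refined invariants of Block and G\"ottsche}

The refined tropical count of \cite{BG16,IM13} is a symmetric Laurent polynomial in $y$ of degree $\delta=p-g$. Its value at $y=1$ is $N_g(\Delta)$, and its value at $y=-1$ is a signed count of real curves. In \cite{NPS18} it is multiplied by $y^\delta$ and compared with a $\chi_{-y}$-genus. The third classical specialization of that genus is the holomorphic Euler characteristic, at $y=0$. On the tropical side this is the extreme coefficient, which equals $\binom pg$ by \cite[\S2.4]{IM13}. Our first theorem says that this value governs the maximal number of real curves.

\begin{thm}\label{thm:main}
For all $g\geq0$ and $m\geq3$ there is a constant $C(g,m)$ such that every lattice polygon $\Delta$ with $m$ boundary points and $p\geq g$ interior points satisfies
\[
4^{-n}\binom pg\le R_g(\Delta)\le C(g,m)\binom pg
\qquad\mbox{and}\qquad
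R_g(\Delta)\le C(g,m)\,N_g(\Delta)^{1/3}.
\]
\end{thm}

\begin{cor}\label{cor:finite}
For fixed $g$ and $m$, the ratio $R_g(\Delta)/N_g(\Delta)$ tends to zero as $p\to\infty$. Up to lattice equivalence, only finitely many polygons with $m$ boundary points give a fully real problem in genus $g$.
\end{cor}

For $g=0$, the boundedness of $R_0(\Delta)$ in terms of $m$ follows from Khovanskii's theory of fewnomials \cite{Kho91}. The new case is $g>0$, where there is no bound independent of $\Delta$. We use the imaginary normalized differentials that underlie the harmonic amoebas of Krichever and Lang \cite{Kri14,Lan20}. The idea of treating periods as definable functions comes from the work of Pila and Zannier \cite{PZ08}.

\subsection{Rational curves on smooth toric surfaces}

Only finitely many polygons of given perimeter define smooth surfaces, up to equivalence. To reach smooth surfaces we must therefore let $m$ grow. Let $w$ be the lattice width of $\Delta$.

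\begin{thm}\label{thm:rational}
There is an absolute constant $C$ such that, for every lattice polygon $\Delta$ and every integer $k$ with $0\le k\le m-4$,
\[
R_0(\Delta)\le m^{Cm}\,4^{k^2}\,w^{-k}\,N_0(\Delta).
\]
\end{thm}

\begin{cor}\label{cor:smooth}
\begin{enumerate}
\item There is an absolute constant $C'$ such that the count of rational curves is not fully real whenever $\log w\geq C'\sqrt{m\log m}$.
\item There are smooth projective toric surfaces with ample line bundles, given by polygons $\Delta_r$, such that $N_0(\Delta_r)\to\infty$ and $R_0(\Delta_r)\le N_0(\Delta_r)^{0.99}$ for all large $r$.
\end{enumerate}
\end{cor}

So on smooth polarized toric surfaces the count of rational curves need not be fully real, and need not even be so on a logarithmic scale. We know of no earlier example of either kind.

The proof uses the Khovanskii--Rolle method, with iterated Jacobians as in Bihan and Sottile \cite{BS07}. Applied to all of the equations, that method loses a factor exponential in $m^2$, which is too much for these surfaces. We apply it to only $k$ of the point conditions and treat the others by B\'ezout's theorem. We then compare the result with a tropical lower bound for $N_0(\Delta)$.

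These theorems do not decide the original question for the projective plane, where $w=m/3$, and they do not prove the conjectures of \cite{NPS18}. We have not made $C(g,m)$ explicit.

\begin{ex}\label{ex:fib}
Put $f_{-1}=(1,0)$, $f_0=(0,1)$ and $f_{j+1}=f_j+f_{j-1}$. Take the vectors $f_0,\ldots,f_r$ and their rotations by multiples of $90^\circ$. The fan with these $4(r+1)$ rays is obtained from that of $\PP^1\times\PP^1$ by successive blowups, since $f_{j+1}$ subdivides the cone spanned by $f_{j-1}$ and $f_j$. Hence it is smooth. The vectors sum to zero, so they are the inner normals of a polygon $\Delta_r$ whose sides all have lattice length one. Its perimeter grows linearly in $r$ and its width grows exponentially. These are the polygons of Corollary~\ref{cor:smooth}.
\end{ex}

\section{Tropical preliminaries}

\subsection{General configurations}\label{ss:general}

Let $T$ be the torus with coordinates $\xi,\eta$. Let $v_i=(a_i,b_i)$, for $1\le i\le m$, be the primitive inner normals of $\Delta$, each repeated according to the lattice length of its side. A \emph{map of type $(g,\Delta)$} is a smooth connected projective curve $X$ of genus $g$ with distinct points $\sigma_1,\ldots,\sigma_m$ and rational functions $\xi,\eta$ whose divisors are $\sum a_i\sigma_i$ and $\sum b_i\sigma_i$. These functions have degrees
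\[
D_\xi=\tfrac12\textstyle\sum|a_i|,\qquad D_\eta=\tfrac12\textstyle\sum|b_i|.
\]

Irreducible curves in $T$ of genus $g'$ with $m'$ places at infinity move in families of dimension at most $g'+m'-1$, by the usual bound on sections of the logarithmic normal sheaf. It follows that there is a dense Zariski open set $U\subset T^n$, defined over $\RR$, such that the following hold for $z=(z_1,\ldots,z_n)\in U$.
\begin{enumerate}
\item[(a)] Exactly $N_g(\Delta)$ of our curves pass through $z$. They are smooth at the points $z_l=(\xi_l,\eta_l)$, and their normalizations are maps of type $(g,\Delta)$.
\item[(b)] Every map of type $(g,\Delta)$ whose image contains $z_1,\ldots,z_n$ is the normalization of one of these curves.
\end{enumerate}
For (b), note that a multiple cover is unramified at the $\sigma_i$, because the $v_i$ are primitive. Its image then has fewer than $m$ places at infinity.

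We choose $U$ so that the curves form a finite \'etale cover of it. The number of real curves is then locally constant on $U(\RR)$. Its maximum $R_g(\Delta)$ does not change if $U$ is made smaller.

\subsection{The width norm}

Let $v_1,\ldots,v_m$ be any nonzero real vectors that span $\RR^2$ and sum to zero. Define
\[
\|u\|=\tfrac12\sum_i|u\wedge v_i|,\qquad A=\sum_i\|v_i\|,\qquad \Phi=A^{-2}\prod_i\|v_i\|.
\]
Since the $v_i$ sum to zero, $|u\wedge v_i|\le\|u\|$ for each $i$. The zonotope $Z=\sum_i[-v_i/2,v_i/2]$ has area $A$, and $\|u\|=\max_{\zeta\in Z}|u\wedge\zeta|$. Comparing $Z$ with the parallelogram cut out by $|u\wedge\zeta|\le\|u\|$ and $|u'\wedge\zeta|\le\|u'\|$ gives
\begin{equation}\label{eq:wedge}
|u\wedge u'|\le 4\,\|u\|\,\|u'\|/A.
\end{equation}

For the normals of $\Delta$, the number $\|u\|$ is the width of $\Delta$ with respect to the linear form $u$. Thus $w$ is the least norm of a nonzero lattice vector. Also, $Z$ is a rotated copy of $\Delta-\Delta$, so $A\le6\area(\Delta)=6p+3m-6$.

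\begin{lem}\label{lem:reduced}
After a monomial change of coordinates, $D_\xi D_\eta\le A/2$.
\end{lem}

\begin{proof}
The unit ball of the norm is a rotated copy of the polar of $Z$. Its area is at least $8/A$, by Mahler's inequality in the plane. By Minkowski's second theorem, the product of the two successive minima is at most $A/2$. In rank two they are attained on a basis $e_1,e_2$ of the lattice. In this basis $D_\xi=\|e_2\|$ and $D_\eta=\|e_1\|$.
\end{proof}

We use such coordinates from now on.

\subsection{Tropical curves dual to triangulations}\label{ss:trop}

We need three known results.

\smallskip
(T1) \emph{The correspondence theorem} \cite[Theorem~1]{Mik05}. For any generic configuration of $n$ points in $\RR^2$, the number $N_g(\Delta)$ is the sum of the multiplicities of the irreducible tropical curves of degree $\Delta$ and genus $g$ through the points. The multiplicity is the product, over trivalent vertices, of $|u\wedge u'|$, where $u$ and $u'$ are two of the weighted edge directions at the vertex.

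\smallskip
(T2) \emph{Curves of top refined degree} \cite[\S2.4]{IM13}. Order $\ZZ^2$ by an irrational linear form, and take the corresponding configuration of the lattice path algorithm \cite{Mik03}. Let $I$ be a set of $g$ interior lattice points. List the points of $I$ and the boundary lattice points in increasing order as $u_0,\ldots,u_n$. Then an irreducible tropical curve $\Gamma_I$ of genus $g$ passes through the configuration and is dual to a triangulation $\mathcal T_I$ with exactly these vertices. Its edge through the $l$th point is dual to $[u_{l-1},u_l]$. Its multiplicity is the product of twice the areas of the triangles, and is at least $2(p-g)+1$.

\smallskip
(T3) \emph{The real correspondence theorem} \cite[Theorem~3]{Mik05}, with the sign rules of \cite[\S4]{Mik03}. A \emph{phase} of an edge $[u,u']$ is a coset in $(\ZZ/2)^2$ of the subgroup generated by $u-u'$. The edge is \emph{odd} if this subgroup is nonzero. Let $s_1,\ldots,s_n\in(\ZZ/2)^2$. Call $I$ \emph{compatible} with $s$ if the edges of $\mathcal T_I$ can be given phases such that
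\begin{itemize}
\item the phase of $[u_{l-1},u_l]$ contains $s_l$;
\item the three phases of a triangle have no common element if its three edges are odd, and have a common element otherwise.
\end{itemize}
In that case $\Gamma_I$ has positive real multiplicity for the signs $s$. Hence $R_g(\Delta)$ is at least the number of sets $I$ compatible with $s$.

\section{Periods of real curves}\label{sec:periods}

In this section constants depend only on $g$ and $m$. We prove the following bound.

\begin{prop}\label{prop:upper}
We have $R_g(\Delta)\le C\,(D_\xi D_\eta)^g$.
\end{prop}

``Definable'' means definable in the o-minimal structure $\RR_{\mathrm{an,exp}}$ \cite{DM94}. We use two theorems about it. The members of a definable family of sets have a bounded number of connected components \cite[Chapter~3]{vdD98}. The integrals of a semialgebraic family of integrable functions form a definable function of the parameters \cite{CLR00,CM11}.

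\subsection{A semialgebraic family of marked curves}

Consider tuples
\[
s=(X,\sigma_1,\ldots,\sigma_m,t_1,\ldots,t_n)
\]
of the following kind. The curve $X\subset\PP^{g+1}$ is real, smooth and geometrically connected, of genus $g$ and degree $2g+1$. The $\sigma_i$ are distinct complex points that are permuted by the conjugation $\iota$. The $t_l$ are real points different from the $\sigma_i$. Using the Hilbert scheme, we regard these tuples as the points of a semialgebraic set.

Each real curve through $z\in U(\RR)$ gives such a tuple. Indeed, $z_l$ is a smooth point, so it has a real preimage $t_l$ in the normalization, and we may embed the normalization by $|(2g+1)t_1|$.

By Hardt's theorem \cite[Theorem~9.3.2]{BCR98}, the set of tuples is a finite union of connected semialgebraic pieces $H$ over which the family of marked surfaces $X(\CC)$ is semialgebraically trivial. The pieces depend only on $g$ and $m$.

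Fix a piece $H$, and write $X^\circ=X(\CC)\smallsetminus\{\sigma_i\}$. In one fiber, choose semialgebraic simple closed curves $\gamma_1,\ldots,\gamma_{2g}$ in $X^\circ$ that form a basis of $H_1(X,\ZZ)$. Choose also semialgebraic paths $\lambda_l$ in $X^\circ$ from $t_1$ to $t_l$. Transport them by the trivialization. Since $H$ is connected, the action of $\iota$ on the $\sigma_i$ and on $H_1(X^\circ,\ZZ)$ is constant.

\subsection{Normalized differentials}

Let $a\in\RR^m$ have sum zero. There is a unique differential $\omega_a$ on $X$ that is regular on $X^\circ$, has at most a simple pole with residue $a_i$ at $\sigma_i$, and has purely imaginary periods. Define real numbers
\[
\beta_j(a,s)=\frac1{2\pi i}\int_{\gamma_j}\omega_a,\qquad
\ell_l(a,s)=\operatorname{Re}\int_{\lambda_l}\omega_a .
\]
If a function $f$ has divisor $\sum a_i\sigma_i$, then $\omega_a=df/f$. In that case $\beta_j$ is the winding number of $f$ along $\gamma_j$, and $\ell_l=\log|f(t_l)/f(t_1)|$.

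\begin{lem}\label{lem:definable}
The functions $\beta_j$ and $\ell_l$ are definable in $(a,s)$.
\end{lem}

\begin{proof}
The spaces $H^0(X,\Omega^1(\sum\sigma_i))$ form an algebraic vector bundle over the parameter space. On each stratum of a finite stratification it has a basis of rational forms. Their pullbacks to the paths $\gamma_j$ and $\lambda_l$ are semialgebraic families of integrable functions, so their integrals are definable in $s$. The coordinates of $\omega_a$ in this basis are the unique solution of a real linear system. Its coefficients are these integrals and the residues, so the solution is definable.
\end{proof}

The same linear system shows that $\omega_a$ depends continuously on $s$. The next lemma is where reality halves the number of periods.

\begin{lem}\label{lem:half}
Suppose that $a$ is invariant under the permutation induced by $\iota$. As $s$ ranges over $H$, the vector $\beta(a,s)\in\RR^{2g}$ stays in an affine subspace of dimension $g$.
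\end{lem}

\begin{proof}
By uniqueness, $\overline{\iota^*\omega_a}=\omega_a$. The periods are imaginary, so the period homomorphism on $H_1(X^\circ,\ZZ)$ is anti-invariant under $\iota$. Its values on small loops around the $\sigma_i$ do not depend on $s$. Two such homomorphisms, divided by $2\pi i$, therefore differ by an anti-invariant element of $H^1(X,\RR)$. Since $\iota$ reverses the intersection form, its two eigenspaces are isotropic, and so both have dimension $g$.
\end{proof}

\begin{lem}\label{lem:winding}
Let $s\in H$, and let $f$ be a rational function of degree $D\geq1$ on $X$ with no zeros or poles on $X^\circ$. Then its winding number along $\gamma_j$ is at most $CD$ in absolute value.
\end{lem}

\begin{proof}
Let $E$ be the divisor of poles. The bundle $\mathcal O_X(D)(-E)$ has degree $2gD$, so it has a nonzero section. A curve embedded by a complete linear series of degree $2g+1$ is projectively normal. Hence $f=P/Q$ for forms $P$ and $Q$ of degree $D$.

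Identify $\PP^{g+1}(\CC)$ with the set of Hermitian projectors of rank one. For $|\theta|=1$, the function $\operatorname{Im}(\theta P\overline Q)$ on unit vectors is a real polynomial of degree $D$ in the entries of the projector. The loops $\gamma_j$ form a semialgebraic family of sets of dimension one, so their Zariski closures are curves of bounded degree. For general $\theta$ the polynomial vanishes on no component of this closure. By B\'ezout's theorem it has at most $CD$ zeros on $\gamma_j$. On the other hand, if the winding number is $k$, then $\theta f$ is real at no fewer than $2|k|$ points of $\gamma_j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}

Fix $z\in U(\RR)$, and write $a=(a_i)$ and $b=(b_i)$. Choose a tuple for each real curve through $z$. It suffices to count the curves whose tuple lies in a given piece $H$. We may assume that $a$ and $b$ are invariant under $\iota$, since otherwise there are none.

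Each such curve has winding vectors $\beta,\beta'\in\ZZ^{2g}$, for $\xi$ and $\eta$. An affine subspace of dimension $g$ projects injectively to some $g$ coordinates. By Lemmas~\ref{lem:half} and~\ref{lem:winding}, there are at most
\[
(2CD_\xi+1)^g\,(2CD_\eta+1)^g
\]
possible pairs $(\beta,\beta')$. Fix one, and let $F\subset H$ be defined by
\[
\beta(a,s)=\beta,\quad \beta(b,s)=\beta',\quad
\ell_l(a,s)=\log|\xi_l/\xi_1|,\quad \ell_l(b,s)=\log|\eta_l/\eta_1|
\]
for all $l$. Regard $a$, $b$ and the right hand sides as real parameters. By Lemma~\ref{lem:definable}, $F$ is a member of a definable family that is independent of $\Delta$ and $z$. So it has a bounded number of connected components.

We claim that each component contains the tuple of at most one curve. For $s\in F$, all periods of $\omega_a$ and $\omega_b$ lie in $2\pi i\ZZ$. Therefore
\[
\xi=\xi_1\exp\int_{t_1}\omega_a,\qquad \eta=\eta_1\exp\int_{t_1}\omega_b
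\]
define a real map of type $(g,\Delta)$ that depends continuously on $s$. It sends $t_l$ to $(\pm\xi_l,\pm\eta_l)$. The signs are constant on each component.

On a component that contains the tuple of a curve through $z$, all the signs are positive. By \S\ref{ss:general}(b), every point of that component gives one of the finitely many curves through $z$. The condition that the image lie in a given curve is closed. By connectedness, the image is constant on the component. This proves the claim and the proposition. \qed

\section{Polygons of bounded perimeter}

We now prove the lower bounds needed for Theorem~\ref{thm:main}.

\subsection{Many real curves}

\begin{prop}\label{prop:lower}
We have $R_g(\Delta)\geq4^{-n}\binom pg$.
\end{prop}

\begin{proof}
Give each edge $[u,u']$ of $\mathcal T_I$ the phase $\{u,u'\}$ modulo $2$. If the vertices of a triangle are distinct modulo $2$, then its edges are odd and its phases have no common element. If two vertices are congruent, their class lies in all three phases. So $I$ is compatible with the signs $s_l=u_l$ modulo $2$. There are $\binom pg$ sets $I$ and $4^n$ sign vectors. Apply (T3) to the most frequent sign vector.
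\end{proof}

\subsection{Many more complex curves}

\begin{prop}\label{prop:cube}
There is $c=c(g,m)>0$ such that $N_g(\Delta)\geq c\,p^{3g}$.
\end{prop}

\begin{proof}
Since $N_g(\Delta)\geq1$, we may assume that $g\geq1$ and that $p$ is large. Apply a real affine transformation after which $\Delta$ has area $1$ and diameter bounded by an absolute constant. Measure lengths, areas and angles after this transformation.

Put $V=2p+m-2$. By Pick's formula, a convex subset of $\Delta$ of area $\alpha$ that contains three non-collinear lattice points contains at most $\alpha V+2$ lattice points.

Fix a small $\varepsilon>0$ and put $\varepsilon'=\varepsilon/(2g+m)$. We choose the points of $I$ one at a time. Call a lattice point \emph{old} if it lies on the boundary or has already been chosen. We require of each new point $u$ that
\begin{enumerate}
\item[(i)] $u$ has distance at least $\varepsilon$ from every old point;
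\item[(ii)] for any two old points at distance at least $\varepsilon'$, the triangle that they form with $u$ is degenerate or has area at least $\varepsilon\varepsilon'$.
\end{enumerate}

Each of these at most $(m+g)^2$ conditions excludes at most $O(\varepsilon V)+2$ points. For (i), if the disc contains two lattice points of $\Delta$, take the convex hull of its intersection with $\Delta$ and a vertex of $\Delta$ not collinear with them. This set has area $O(\varepsilon)$. For (ii), the excluded points lie in a strip of width $4\varepsilon$. If there is one, the strip contains three non-collinear lattice points. So for small $\varepsilon$ and large $p$ there are at least $p/2$ choices at each step. We obtain at least $(p/2)^g/g!$ sets $I$.

Fix such a set $I$. Consider a triangle of $\mathcal T_I$ with a vertex in $I$, and let $u$ be its most recently chosen vertex. If the side opposite to $u$ has length at least $\varepsilon'$, then the area is at least $\varepsilon\varepsilon'$ by (ii). Call the triangle \emph{large} in this case. Otherwise, by (i), the other two vertices lie on the boundary and the angle at $u$ is less than $\pi\varepsilon'/\varepsilon$.

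There are $2g+m-2$ triangles. So those that are not large contribute less than $\pi$ to the total angle $2\pi g$ at the points of $I$. Each large triangle contributes at most $\pi$. Hence there are at least $2g$ large triangles, and $\Gamma_I$ has multiplicity at least $(\varepsilon\varepsilon'V)^{2g}$. Summing over $I$ and using (T1) gives the result.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:finite}}

By Lemma~\ref{lem:reduced}, $D_\xi D_\eta\le3p+2m$. So Proposition~\ref{prop:upper} gives $R_g(\Delta)\le C(p+m)^g$. For $p\geq g$ this is at most a constant times $\binom pg$. Propositions~\ref{prop:lower} and~\ref{prop:cube} give the other two inequalities of the theorem.

By (T1) and (T2), $N_g(\Delta)\geq(2(p-g)+1)\binom pg$. Hence the ratio $R_g/N_g$ tends to zero, and a fully real problem has bounded $p$. Then both widths $D_\xi$ and $D_\eta$ are bounded, which leaves finitely many polygons up to translation. \qed

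\section{Rational curves}

In this section $g=0$ and $n=m-1$, and $C$ denotes absolute constants. Theorem~\ref{thm:rational} follows at once from the next two propositions.

\begin{prop}\label{prop:Nlower}
We have $N_0(\Delta)\geq m^{-Cm}\,\Phi$.
\end{prop}

\begin{prop}\label{prop:Rupper}
For $0\le k\le m-4$ we have
\[
R_0(\Delta)\le m^{Cm}\,4^{k^2}w^{-k}\,\Phi
\qquad\mbox{and}\qquad
N_0(\Delta)\le m^{Cm}\,\Phi.
\]
\end{prop}

\subsection{A tropical curve of large multiplicity}

A trivalent tree with leaves labelled by $v_1,\ldots,v_m$ has edge directions determined by balancing, and hence a multiplicity as in (T1). Let $\mu$ be the largest multiplicity of such a tree. This makes sense for real vectors too.

\begin{lem}\label{lem:tree}
There is an absolute constant $c>0$ such that $\mu\geq c\,(e^8m^2)^{-m}\Phi$ for all nonzero real vectors $v_1,\ldots,v_m$ that span $\RR^2$ and sum to zero.
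\end{lem}

\begin{proof}
Let $v_1$ have the least norm, and put $\varepsilon=\|v_1\|/A$. Then $\varepsilon\le1/m$.

Suppose first that $\varepsilon\geq1/8$, so that $m\le8$. The ratio $\mu/\Phi$ is continuous and invariant under $\mathrm{GL}_2(\RR)$. It is also positive. To see this, arrange the $v_i$ as consecutive edges of a convex polygon, and take the tree dual to a triangulation that uses all $m$ division points. After a linear transformation, $Z$ lies between the discs of radii $1$ and $\sqrt2$. The collections normalized in this way with $\varepsilon\geq1/8$ form a compact set. So $\mu\geq c\,\Phi$ in this case.

Now suppose that $\varepsilon<1/8$. This forces $m\geq4$, since $\varepsilon=1/3$ when $m=3$. We use induction on $m$. Choose $j$ with
\[
\mu_0:=|v_1\wedge v_j|\geq2\|v_1\|/m.
\]
Replace $v_1$ and $v_j$ by their sum, and mark the data of the new collection with a prime. By \eqref{eq:wedge},
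\[
\|u\|'\geq\|u\|-|u\wedge v_1|\geq(1-4\varepsilon)\|u\|.
\]
In particular the new vectors span. We also have $A'\le A$ and $(1-4\varepsilon)^m\geq e^{-8}$.

Next, $\|v_1+v_j\|\geq|(v_1+v_j)\wedge v_j|=\mu_0$. Therefore
\[
\|v_j\|\le\|v_1+v_j\|+\|v_1\|\le m\,\|v_1+v_j\|.
\]
Combining these estimates gives
\[
\mu_0\,\Phi'\geq e^{-8}\,\mu_0\,\frac{\|v_1+v_j\|}{\|v_1\|\,\|v_j\|}\,\Phi\geq e^{-8}m^{-2}\,\Phi.
\]
Splitting the new leaf into $v_1$ and $v_j$ shows that $\mu\geq\mu_0\mu'$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Nlower}]
Give a tree of multiplicity $\mu$ positive edge lengths, and place marked points on $m-1$ of its ends. The two incoming edges at each vertex are not parallel. So the marked points determine the vertices one after another, moving toward the unmarked end. A small perturbation of the points is therefore a generic configuration that lies on a tropical curve of the same type. By (T1), $N_0(\Delta)\geq\mu$. Now apply Lemma~\ref{lem:tree}.
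\end{proof}

\subsection{The equations}

Let $m\geq4$. Parameterize a rational curve through $z$ so that $z_l$ has preimage $t_l$, with $t_1=\infty$, $t_2=0$ and $t_3=1$. The $M=2m-4$ unknowns $\sigma_1,\ldots,\sigma_m,t_4,\ldots,t_n$ satisfy the $M$ equations
\begin{equation}\label{eq:system}
\prod_i(t_l-\sigma_i)^{a_i}=\xi_l/\xi_1,\qquad
\prod_i(t_l-\sigma_i)^{b_i}=\eta_l/\eta_1\qquad(2\le l\le n).
\end{equation}
Call the left hand sides $F_1,\ldots,F_M$, in order of increasing $l$. They are invertible away from the zeros of
\[
Q=\prod_{l=2}^n\prod_{i=1}^m(t_l-\sigma_i),
\]
which has degree at most $m$ in each unknown. By generic smoothness, we may shrink $U$ so that all solutions of \eqref{eq:system} with $Q\neq0$ are nondegenerate.

For a real curve the $t_l$ are real, and $\overline{\sigma_i}=\sigma_{\tau(i)}$ for an involution $\tau$ with $v_{\tau(i)}=v_i$. There are at most $m!$ such involutions. Fix one. These reality conditions define a real subspace $E\cong\RR^M$ of $\CC^M$, on which $Q$ and the $F_j$ are real. Put
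\[
\Omega=E\cap\{Q\neq0\},\qquad \psi_j=\log|F_j|.
\]

A \emph{system of level $s$} is a system on $\Omega$ of the form
\[
\psi_1=c_1,\ \ldots,\ \psi_{M-s}=c_{M-s},\qquad P_0=\cdots=P_{s-1}=0.
\]
Here the $c_j$ are real numbers, and $P_r$ is a polynomial that is real on $E$ and has degree at most $3m\,2^r$ in each unknown. Such a system is semialgebraic, so it has finitely many nondegenerate solutions. Distinct real curves with involution $\tau$ give distinct nondegenerate solutions of one system of level $0$.

\subsection{The Khovanskii--Rolle step}

\begin{lem}\label{lem:rolle}
If a system of level $s<M$ has $\nu$ nondegenerate solutions, then some system of level $s+1$ has at least $\nu/2$.
\end{lem}

\begin{proof}
Put $j=M-s$. Let $\Gamma\subset\Omega$ be defined by all of the equations except $\psi_j=c_j$. By Sard's theorem, we may perturb the constant terms so that these equations cut out $\Gamma$ transversally. The $\nu$ solutions persist.

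Let $J$ be $Q$ times the Jacobian determinant of $\psi_1,\ldots,\psi_j,P_0,\ldots,P_{s-1}$ in real linear coordinates on $E$. Each $d\psi_i$ is a linear combination of the forms $d\log(t_l-\sigma_{i'})$. So their wedge product has at most simple poles along $Q=0$, and $J$ is a polynomial. The partial derivatives of the $\psi_i$ stay bounded when one unknown tends to infinity. Hence the degree of $J$ in each unknown is at most
\[
m+3m(2^s-1)\le3m\,2^s.
\]

On $\Gamma$, the function $J/Q$ is the derivative of $\psi_j$ along a nowhere vanishing tangent field. The sign of $Q$ is constant on each component of $\Gamma$. So $J$ has opposite signs at consecutive solutions on a component. Let $\kappa$ be the number of noncompact components that contain a solution. If $\varepsilon$ is a small regular value of $J|_\Gamma$, then $J-\varepsilon$ has at least $\nu-\kappa$ nondegenerate zeros on $\Gamma$.

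To account for $\kappa$, let $q=1+\sum_i\sigma_i\sigma_{\tau(i)}+\sum_{l\geq4}t_l^2$. The function $\rho=q\,(1+Q^{-2})$ is positive and proper on $\Omega$. Let $B$ be a large regular value of $\rho|_\Gamma$. Each of the $\kappa$ components meets $\rho=B$. So the polynomial $q\,(1+Q^2)-BQ^2$ has at least $\kappa$ nondegenerate zeros on $\Gamma$. Its degree in each unknown is at most $2m+2\le3m$.

One of these two polynomials has at least $\nu/2$ nondegenerate zeros on $\Gamma$. Take it as $P_s$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Rupper}}

Apply Lemma~\ref{lem:rolle} a total of $2k$ times. It remains to bound the number of nondegenerate solutions of a system of level $2k$, and to multiply the bound by $4^k\,m!$.

In such a system, both equations \eqref{eq:system} have been removed for each of the last $k$ points. Since $k\le n-3$, the parameters $t_l$ of these points are among the unknowns. They now occur only in the polynomials $P_r$.

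Write each remaining equation as $F_j^2=e^{2c_j}$ and clear denominators. A nondegenerate real solution is an isolated complex solution. We apply B\'ezout's theorem on $(\PP^1)^M$. It bounds the number of isolated solutions by a sum over the $M!$ bijections from equations to unknowns. Each term is the product of the degrees of the equations in their assigned unknowns.

Give $\sigma_i$ the weight $4\|v_i\|/A$, and give each $t_l$ the weight $1$. Every weight is at least $w/A$. The product of all the weights is $4^mA^{2-m}\Phi$. By \eqref{eq:wedge},
\[
|a_i|=|v_i\wedge e_2|\le D_\xi\cdot4\|v_i\|/A,
\]
and similarly for $b_i$. So in any unknown, the degree of a remaining equation is at most $2D_\xi$ or $2D_\eta$ times the weight of that unknown. There are $m-2-k$ remaining equations of each kind.

In a nonzero term, the last $k$ parameters $t_l$ are assigned to polynomials $P_r$. Exactly $k$ other unknowns are assigned to the other polynomials $P_r$. By Lemma~\ref{lem:reduced}, $4D_\xi D_\eta\le2A$. So the term is at most
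\[
\Bigl(\prod_{r=0}^{2k-1}3m\,2^r\Bigr)\,(2A)^{m-2-k}\cdot4^mA^{2-m}\Phi\cdot(A/w)^k
\ \le\ (3m)^{2m}\,8^m\,4^{k^2}\,w^{-k}\,\Phi.
\]
Multiplying by $M!\,4^k\,m!$ gives the bound for $R_0(\Delta)$. The same computation with $k=0$, applied to the complex solutions of \eqref{eq:system}, gives the bound for $N_0(\Delta)$. \qed

\section{Smooth toric surfaces}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
(1) For $m\le4$ this follows from Corollary~\ref{cor:finite}. Let $m\geq5$, and put
\[
k=\min\{m-4,\ \lfloor\log_{16}w\rfloor\}.
\]
Then $4^{k^2}w^{-k}\le w^{-k/2}$. By Theorem~\ref{thm:rational}, it suffices to show that $\frac k2\log w>Cm\log m$.

Assume $\log w\geq C'\sqrt{m\log m}$ with $C'$ large. If $k=m-4$, then $k\geq m/5$ and $\log w\geq C'\log m$, which is enough. Otherwise $k\geq\frac16\log w$, so that
\[
\tfrac k2\log w\geq\tfrac1{12}\,C'^2\,m\log m,
\]
which is again enough.

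(2) Let $\Delta_r$ be as in Example~\ref{ex:fib}, so $m=4(r+1)$. Let $\varphi$ be the golden ratio, and write $|\cdot|$ for the Euclidean norm. Then $|f_j|$ is comparable to $\varphi^j$. The normals of $\Delta_r$ are invariant under rotation by $90^\circ$, so
\[
|u|\,|f_r|\le\|u\|\le\sqrt2\,|u|\sum_{j=0}^r|f_j|.
\]
It follows that $\log w\geq r\log\varphi-O(1)$, and that
\[
\log\Phi\le4\sum_{j=0}^r\bigl((r+j)\log\varphi+O(1)\bigr)=6r^2\log\varphi+O(r).
\]
By Proposition~\ref{prop:Rupper}, $\log N_0(\Delta_r)\le2.89\,r^2$ for large $r$. Also $N_0(\Delta_r)\geq2p+1$, which tends to infinity.

Now apply Theorem~\ref{thm:rational} with $k=\lfloor r/6\rfloor$. For large $r$ it gives
\[
R_0(\Delta_r)\le N_0(\Delta_r)\,
\exp\Bigl(\Bigl(\frac{\log4}{36}-\frac{\log\varphi}6\Bigr)r^2+O(r\log r)\Bigr)
\le N_0(\Delta_r)\,e^{-0.04\,r^2}.
\]
Since $0.04>0.01\cdot2.89$, the right hand side is at most $N_0(\Delta_r)^{0.99}$.
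\end{proof}

\end{document}
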